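\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\def\<{\langle}
\def\>{\rangle}

\title[The critical dimension]{Curvature estimates for the scalar curvature equation up to the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove curvature estimates, independent of the gradient and the height, for admissible graphs of prescribed scalar curvature in dimensions $n\le8$. They fail for $n=9$. As consequences, uniformly elliptic entire scalar-flat graphs are hyperplanes for $n\le 8$, and two barriers enclose a smooth closed hypersurface of prescribed scalar curvature for $n\le7$, but not always for $n=8$. The main step is a weighted integral inequality which takes the place of both the monotonicity formula and Simons' theorem on stable cones.
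\end{abstract}
\maketitle

\section{Introduction}

Heinz's interior estimate \cite{H} for the Weyl problem was carried to higher dimensions by Guan and Qiu \cite{GQ}. They treated isometric immersions with positive scalar curvature, and convex solutions of
\begin{equation}\label{eq}
\sigma_2(\kappa_1,\dots,\kappa_n)=f(X,\nu),\qquad X=(x,z)\in\R^n\times\R .
\end{equation}
Here $\kappa_i$ are the eigenvalues of the second fundamental form $A$, and $\nu$ is the normal. Their estimates depend on the $C^1$ norm of the hypersurface as a graph. Such a bound is unavailable when the topology of the solution is not known in advance, so it is natural to ask when one can do without it. The answer depends on the dimension.

A solution is \emph{admissible} if $\kappa\in\Gamma_2=\{\sigma_1>0,\sigma_2>0\}$. Graphs carry the downward normal and boundaries the outward normal. All data are smooth. For graphs we assume
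\begin{equation}\label{f}
\Lambda^{-1}\le f\le\Lambda,\qquad |Df|+|D^2f|\le\Lambda f,\qquad f_z\ge0 .
\end{equation}

\begin{theorem}\label{T1}
Let $3\le n\le8$, let $D\subset B_R\subset\R^n$ be open, and let $u\in C^\infty(D)\cap C(\bar D)$ vanish on $\partial D$. Suppose that the graph of $u$ is an admissible solution of \eqref{eq}, with $f$ as in \eqref{f}. Then for every $d>0$,
\[
\sup_{\{u\le-d\}}|A|\le C(n,R,\Lambda,d).
\]
This is false for $n=9$.
\end{theorem}

For graphs with bounded gradient much is known. Estimates of Pogorelov type were proved by Sheng, Urbas and Wang \cite{SUW}. The convexity assumption of \cite{GQ} was removed by Qiu \cite{Q} for $n=3$; see Fan and Shankar \cite{FS} for $n=4$. After Li and Wu \cite{LW} settled the $\sigma_2$-Hessian equation, Qiu and Yan \cite{QY} obtained the interior estimate for $f=1$ in every dimension. All these bounds involve the $C^1$ norm.

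Theorem \ref{T1} follows from a local estimate. We write $\B_r(X)$ for balls in $\R^{n+1}$, and omit the center when it is $0$.

\begin{theorem}\label{T2}
Let $3\le n\le8$ and $s>1$. Let $M\ni0$ be an admissible graph over $B_r$ satisfying \eqref{eq} and \eqref{f}. Then $|A|(0)$ is bounded in terms of $n,r,\Lambda,s$ and $\int_{M\cap\B_r}|A|^s$ only.
\end{theorem}

The same proof gives a Bernstein theorem. Let $H=\sigma_1(\kappa)$. The linearization of \eqref{eq} has principal coefficients $H-\kappa_i$.

\begin{theorem}\label{T3}
Let $M$ be an entire graph over $\R^n$, $3\le n\le8$, with zero scalar curvature. If $H-\kappa_i\ge\delta|A|$ on $M$ for all $i$ and some $\delta>0$, then $M$ is a hyperplane.
\end{theorem}

No growth is assumed. For $n=3$ and $A\neq0$ this is due to Silva Neto \cite{SN}; see also \cite{ASZ}.

Closed solutions of \eqref{eq} were constructed by Caffarelli, Nirenberg and Spruck \cite{CNS} and by Guan, Ren and Wang \cite{GRW}. They lie between two spherical barriers, and a radial monotonicity condition on $f$ keeps them star-shaped. Theorem \ref{T1} removes both restrictions.

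\begin{theorem}\label{T4}
Let $2\le n\le7$, let $\emptyset\ne D_-\Subset D_+\Subset\R^{n+1}$ be smooth open sets, and let $f\in C^\infty(\bar D_+\times\mathbb S^n)$ be positive. Suppose that
\begin{enumerate}
\item $\partial D_+$ is admissible and satisfies $\sigma_2>f(X,\nu)$;
\item $\partial D_-$ satisfies $\sigma_2<f(X,\nu)$ wherever it is admissible.
\end{enumerate}
Then there is a smooth open set $\Omega$ with $D_-\subset\Omega\Subset D_+$ whose boundary is an admissible solution of \eqref{eq}. This is false for $n=8$.
\end{theorem}

The critical dimensions exceed those of minimal hypersurfaces by one. This is suggested by the work of Barbosa and do Carmo \cite{BdC}, who extended Simons' computation \cite{Si} to scalar-flat cones. We know of no monotonicity formula that would produce cones from solutions. The method of Schoen, Simon and Yau \cite{SSY} needs no cones, but it only reaches integrability exponents below $5+4/\sqrt n$, which is too little for $n=7,8$.

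We add to the Simons and stability inequalities two first order identities, coming from the first two Newton tensors. One combination of the four is pointwise positive, even where the equation degenerates. It bounds $\int H^3|x|^{-4}$ on eight-dimensional graphs (Proposition \ref{key}). Combinations of integral identities, built on the Green function, were used for stable minimal hypersurfaces in $\R^7$ by Hong, Li and Wang \cite{HLW}.

Two questions are not settled here. One is whether $s=1$ is allowed in Theorem \ref{T2}; that integral is always locally bounded. The other is whether, without uniform ellipticity, the graph in Theorem \ref{T3} must be a cylinder over a plane curve.

Section 2 contains the basic inequalities and Section 3 the weighted estimate. The estimates in Theorems \ref{T1}--\ref{T3} are proved in Section 4. Theorem \ref{T4} and the counterexamples are in Section 5.

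\section{Preliminaries}

In this section $n\ge3$ is arbitrary. Let $\G$ be the class of hypersurfaces
\[
M=\{(x,u(x)):x\in B_4,\ u(x)<4\}
\]
with the following properties. The function $u$ is continuous on $\bar B_4$ and smooth where $u<4$. Moreover $H\ge0$, and \eqref{eq} holds with $f>0$ or $f\equiv0$, where
\[
f\le\Lambda,\qquad|Df|+|D^2f|\le\Lambda f,\qquad f_z\ge0 .
\]
This class is preserved by magnifying small balls. Constants $c,C>0$ depend on $n,\Lambda$ and the data of the statement being proved. Integrals are over $M$.

Let $E$ be the upward unit vector, and set
\[
w=-\nu\cdot E>0,\quad P=Hg-A,\quad L=P^{ij}\nabla_i\nabla_j,\quad q=\tr(PA^2),\quad Y=\nabla\log H .
\]
We use a principal frame. Then $P$ has eigenvalues $F_i=H-\kappa_i\ge0$, and we write $\<V,W\>_P=\sum F_iV_iW_i$. Recall that $X_{ij}=-h_{ij}\nu$ and $\dv P=0$. With $\nabla f$ denoting the gradient of $f(X,\nu)$ on $M$,
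\begin{equation}\label{id}
LX=-2f\nu,\quad L\nu=\nabla f-q\nu,\quad \dv(PA)=\nabla f,\quad P\nabla z=H\nabla z+\nabla w .
\end{equation}
Since $2f=H^2-|A|^2\le F_i(H+\kappa_i)$, we have $|A|\le H$ and
\begin{equation}\label{small}
f|V|^2\le H|V|_P^2,\qquad f(1+H)^2\le CH^2,\qquad f+|\nabla f|\le Cf(1+H)\le CH .
\end{equation}
Also $\nabla f\cdot E=f_z+wf_X\cdot\nu-f_\nu\cdot\nabla w$, so
\begin{equation}\label{Lw}
Lw+qw\le-f_z+Cf(w+|\nabla w|)\le C\big(Hw+\sqrt H\,|\nabla w|_P\big).
\end{equation}
If $f\equiv0$, then $H$ may vanish. Formulas containing $Y$ are understood on $\{H>0\}$. The remaining set contributes nothing, because $A$ and its derivatives vanish almost everywhere on it.

\begin{lemma}\label{alg}
We have $-\frac{n-2}nH\le\kappa_i\le H$, and all but one of the $F_i$ are at least $H/4$. For some $c_0=c_0(n)\in(0,1)$,
\begin{equation}\label{rank}
F_i\kappa_i^2\le(1-c_0)q+CH\quad\text{for each } i.
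\end{equation}
If $n=8$, then $q\le\frac{21}{16}H^3$.
\end{lemma}

\begin{proof}
Normalize $H=1$. The first two claims follow from $\sum\kappa_j^2\le1$. Put $q_i=q-F_i\kappa_i^2$. If $\kappa_i\le\frac12$, then $\sum F_j\kappa_j=2\sigma_2$ gives
\[
F_i\kappa_i^2\le2(F_i\kappa_i)^2\le C(\sigma_2+q_i).
\]
If $\kappa_i>\frac12$, then $F_j\ge\frac18$ for $j\ne i$, and
\[
F_i\kappa_i^2\le F_i\kappa_i\le\sigma_2+\tfrac12\textstyle\sum_{j\ne i}\kappa_j^2\le\sigma_2+4q_i .
\]
By homogeneity this proves \eqref{rank}. For $n=8$, sum the inequalities $(\kappa_j+\frac34)(\kappa_j-\frac14)^2\ge0$ to get $-\sum\kappa_j^3\le\frac14|A|^2+\frac1{16}$. Hence $q=|A|^2-\sum\kappa_j^3\le\frac{21}{16}$.
\end{proof}

The next lemma is a form of the computation of Shankar and Yuan \cite{SY}; see also \cite{QY}. We need its exact coefficients.

\begin{lemma}\label{simons}
Let $c_i=c(\kappa_i/H)$, where
\[
c(t)=\frac{2(n+1+(n-3)t)}{n+1-4t+2nt^2}.
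\]
For every $\ep>0$,
\begin{equation}\label{LH}
LH\ge H\sum(c_i-\ep)F_iY_i^2-qH-C_\ep H^2 .
\end{equation}
We always have $c_i\ge4/n$. There is $\delta_0(n)>0$ such that all $c_i\ge5/4$ wherever $q\le\delta_0H^3$.
\end{lemma}

\begin{proof}
Contracting Simons' identity with $P$ gives
\[
LH=|\nabla A|^2-|\nabla H|^2+\Delta f-qH+2f|A|^2 .
\]
Fix $i$ and put $t_j=\kappa_j/H$, $t=t_i$ and $a_j=h_{jji}$. Then $\sum a_j=H_i$ and $\sum t_ja_j=H_i-\nabla_if/H$. Since $\sum t_j=1$ and $\sum t_j^2\le1$, completing squares gives, for all $\alpha,\beta$,
\[
a_i^2+3\sum_{j\ne i}a_j^2\ge2\sum_j(\alpha+\beta t_j)a_j-\frac{(n+2)\alpha^2+2(1+2t)\alpha\beta+(1+2t^2)\beta^2}3 .
\]
Choose
\[
(\alpha,\beta)=\frac{3H_i\,(2t^2-2t,\ n+1-2t)}{n+1-4t+2nt^2}.
\]
The right side becomes $H_i^2+(1-t)c(t)H_i^2-2\beta\nabla_if/H$. Summing over $i$ and using the Codazzi equations, we get
\[
|\nabla A|^2-|\nabla H|^2\ge H\sum c_iF_iY_i^2-C|Y||\nabla f| .
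\]
By \eqref{small},
\[
C|Y||\nabla f|+|\Delta f|\le Cf(1+H)(|Y|+1+H)\le\ep H|Y|_P^2+C_\ep H^2 .
\]
This proves \eqref{LH}. The inequality $c(t)\ge4/n$ is equivalent to $(nt+n-2)(4t-n-1)\le0$. Finally, if $q/H^3=\sum t_j^2(1-t_j)$ is small, then each $t_j$ is near $0$ or $1$, and $c(0)=2$, $c(1)=4/3$.
\end{proof}

\begin{lemma}\label{graph}
For compactly supported Lipschitz $\varphi$,
\begin{equation}\label{stab}
\int q\varphi^2\le(1+\ep)\int|\nabla\varphi|_P^2+C_\ep\int H\varphi^2 .
\end{equation}
If $\B_{4r}(X_0)\subset B_4\times(-\infty,4)$, then
\begin{equation}\label{growth}
|M\cap\B_r(X_0)|\le Cr^n,\qquad\int_{\B_r(X_0)}H\le Cr^{n-1}.
\end{equation}
If $|x_0|\le2$ and $r\le1$, then
\begin{equation}\label{dw}
\int_{\{|x-x_0|<r,\ |z|<3\}}|\nabla w|_P^2\le Cr^{n-3}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{stab}, multiply \eqref{Lw} by $\varphi^2/w$, integrate by parts and use Young's inequality.

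Extended vertically, $\nu$ is a unit field with divergence $H\ge0$. Hence every bounded piecewise smooth region $U$ below the graph and below height $4$ satisfies
\begin{equation}\label{outer}
|\partial U\cap M|\le|\partial U\setminus M|,
\end{equation}
provided that $\nu$ is defined over $U$. In general, apply this to $U\cap\{u<t\}$ and average over $t$ in an interval of length $r$ above $U$, or argue directly as follows. For $0\le\eta\le1$ supported in $B_{2r}(x_0)$, test $H=\dv(wDu)\ge0$ with $\eta\,\chi(u)$. Here $\chi=0$ below $z_0-r$, and $\chi$ increases linearly up to $z_0+r$ and is constant above it. If $u<4$ on $B_{2r}(x_0)$, this gives
\[
\int_{\{|u-z_0|<r\}}\eta\,w|Du|^2\,dx\le Cr^n,
\]
and so the area bound.

To cover graphs which reach height $4$, we add to the definition of $\G$ the requirement that \eqref{outer} hold for all such regions $U\Subset B_4\times(-\infty,4)$. It is automatic for truncations of graphs that are smooth, with $H\ge0$, over all of $B_4$. We check it for Theorem \ref{T1} in Section 4. The area bound follows by taking for $U$ the part of a ball below the graph.

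Now let $\zeta$ be an ambient function with compact support on $M$. Testing $\Delta z=Hw$ and $Lz=2fw$ with $\zeta$, and using \eqref{id}, we find
\begin{align}
\int Hw\zeta&=-\int(\zeta_z+w\,\partial_\nu\zeta),\label{v1}\\
\int H\zeta_z&=\int w\,(\tr_{TM}D^2\zeta-2H\partial_\nu\zeta-2f\zeta).\label{v2}
\end{align}
Take $\zeta=\eta(x)\chi(z)$ with cutoffs at scale $r$, where now $\chi$ decreases from $1$ to $0$. Since $w\,dA=dx$, identity \eqref{v1} bounds the integral of $Hw$ over $B_{2r}(x_0)\times(-\infty,z_0+2r)$ by $Cr^{n-1}$. Then \eqref{v2}, with $\chi'\le-c/r$ on $|z-z_0|\le r$, gives the second bound in \eqref{growth}.

Finally $L(w^2-2w)\ge2|\nabla w|_P^2-CH$ by \eqref{id}. Test this with a cutoff $\zeta$ for the cylinder in \eqref{dw}. As $|L\zeta|\le CH/r^2$, the integral in \eqref{dw} is at most
\[
C\int_{\operatorname{spt}\zeta}(r^{-2}Hw+H)\le Cr^{n-3}.\qedhere
\]
\end{proof}

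Multiplying \eqref{LH} by $H\eta^2$ and integrating gives
\begin{equation}\label{IS}
\int H^2\Big[\eta^2\Big(\sum(c_i+1-\ep)F_iY_i^2-q-C_\ep H\Big)+2\eta\<Y,\nabla\eta\>_P\Big]\le0 .
\end{equation}
Add $(1+\ep)$ times \eqref{stab} with $\varphi=H\eta$:
\begin{equation}\label{SS}
\int H^2\Big[\eta^2\Big(\sum(c_i-C\ep)F_iY_i^2+\ep q-C_\ep H\Big)-(1+C\ep)|\nabla\eta|_P^2\Big]\le0 .
\end{equation}
In particular, as in \cite{SSY},
\begin{equation}\label{cacc}
\int(|\nabla H|_P^2+qH^2)\eta^2\le C\int H^3(\eta^2+|\nabla\eta|^2).
\end{equation}

We use the following extension of Serre's inequality \cite{Se}; see Wu and Yi \cite{WY}. If $T$ is a smooth positive definite symmetric tensor on a compact hypersurface $\Sigma^n$ with conormal $\mathbf n$, then
\[
\Big(\int_\Sigma(\det T)^{\frac1{n-1}}\Big)^{\frac{n-1}n}\le C(n)\Big(\int_\Sigma\big(|\dv T|+|\tr(TA)|\big)+\int_{\partial\Sigma}|T\mathbf n|\Big).
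\]
Take $T=(\varphi+\ep)(P+g)$ with $\varphi\ge0$ compactly supported, and let $\ep\to0$. Lemma \ref{alg} gives $\det(P+g)\ge c(1+H)^{n-1}$. So, with $d\mu=(1+H)\,dA$,
\begin{equation}\label{sob}
\Big(\int\varphi^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}\le C\int\big(\sqrt H\,|\nabla\varphi|_P+|\nabla\varphi|+H\varphi\big).
\end{equation}

The last lemma is Korevaar's gradient estimate \cite{K}. We include the proof to cover $f\equiv0$.

\begin{lemma}\label{grad}
If $|u|\le1$ on $\bar B_r$, then $w\ge c(r)$ over $B_{r/2}$.
\end{lemma}

\begin{proof}
Let $\varphi=z+2-3|x|^2/r^2$, and maximize $\varphi_+^k/w$ over $B_r$. At the maximum $\nabla\log w=k\nabla\varphi/\varphi$, and \eqref{Lw} gives $(k^2-k)|\nabla\varphi|_P^2\le CkH$. Suppose $w$ is small there. Then $\nabla\varphi\cdot\nabla z\ge\frac12$, so $\nabla w\neq0$ and $H>0$. By \eqref{id},
\[
\<\nabla\varphi,\nabla z\>_P=H\nabla\varphi\cdot\nabla z+\nabla\varphi\cdot\nabla w\ge H/2 .
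\]
Thus $|\nabla\varphi|_P^2\ge H/8$, which is impossible for large $k$.
\end{proof}

\section{Weighted Integral Estimate}

\begin{prop}\label{key}
Let $n=8$, $M\in\G$ and $X_0=(x_0,z_0)\in\B_2$. Then
\[
\int_{\B_{1/2}(X_0)}\frac{H^3}{|x-x_0|^4}\le C\Big(1+\int_{\B_1(X_0)}H^3\Big).
\]
\end{prop}

\begin{proof}
Let $\xi=(x-x_0,0)$ and $0<\tau<1$, and put
\[
R=(|\xi|^2+\tau^2)^{1/2},\quad e=\nabla R,\quad s=\frac{\xi\cdot\nu}R,\quad Z=RY,\quad t_i=\frac{\kappa_i}H .
\]
Then $|e|^2+s^2\le1$. The tangential part $\xi^\top=Re$ satisfies
\[
\nabla_i\xi^\top_j=g_{ij}-z_iz_j-Rs\,h_{ij}.
\]
Take a cutoff $\chi$ for $\B_{1/2}(X_0)\subset\B_1(X_0)$ with $|D\chi|^2\le C\chi$, and write
\[
[\![\,\Phi\,]\!]=\int\Phi\,\chi^2H^2R^{-4}.
\]
We denote by $\mathcal E$ any quantity bounded by
\[
C\ep\,[\![\,H+|Z|_P^2\,]\!]+C_\ep\Big(1+\int_{\B_1(X_0)}H^3\Big).
\]
By Young's inequality, $C_\ep[\![RH]\!]$ is of this type, and so are the cutoff terms
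\[
\int H^3R^{-2}|D\chi|^2,\qquad\int H^2R^{-3}\chi|D\chi|\big(H+\sqrt H\,|Z|_P\big).
\]
The same holds for $[\![H^{-1/2}|\nabla w|_P]\!]$. Indeed, summing \eqref{dw} over dyadic radii gives $\int\chi^2|\nabla w|_P^2R^{-4}\le C$, since $n-3=5$.

\medskip\noindent\emph{Step 1: four inequalities.}
From \eqref{IS} with $\eta=\chi/R$, and \eqref{stab} with $\varphi=H\chi/R$,
\begin{align}
\Big[\!\!\Big[\sum(c_i+1)F_iZ_i^2-2\<Z,e\>_P-R^2q\Big]\!\!\Big]&\le\mathcal E,\label{A}\\
[\![\,R^2q-|Z-e|_P^2\,]\!]&\le\mathcal E.\label{Bb}
\end{align}
Next,
\[
\frac{\dv(H^2R^{-4}P\xi^\top)}{H^2R^{-4}}=2\<Z,e\>_P-4|e|_P^2+7H-|\nabla z|_P^2-2fRs .
\]
We have $w_i=-\kappa_iz_i$, and $F_i\ge H$ when $\kappa_i<0$. Hence
\[
|\nabla z|_P^2\le H+\sum_{\kappa_i<0}|w_iz_i|\le H+H^{-1/2}|\nabla w|_P .
\]
Integrating against $\chi^2$, we obtain
\begin{equation}\label{Cc}
[\![\,2\<Z,e\>_P-4|e|_P^2+6H\,]\!]\le\mathcal E .
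\end{equation}
Similarly, by \eqref{id},
\begin{align*}
\frac{\dv(HR^{-4}PA\xi^\top)}{H^2R^{-4}}={}&\sum F_it_i(Z_ie_i-4e_i^2)-\frac{qRs}H\\
&+\frac{R\,\nabla f\cdot e+2f+\<\nabla w,\nabla z\>_P}H .
\end{align*}
By \eqref{small}, the last fraction is at least $-CRH-CH^{-1/2}|\nabla w|_P$. Therefore
\begin{equation}\label{Dd}
\Big[\!\!\Big[\sum F_it_i(Z_ie_i-4e_i^2)-\frac{qRs}H\Big]\!\!\Big]\le\mathcal E .
\end{equation}
Add \eqref{A}, \eqref{Bb}, \eqref{Cc}, \eqref{Dd} with coefficients $5,6,8,12$. We get $[\![\mathcal Q]\!]\le\mathcal E$, where
\begin{align*}
\mathcal Q={}&\sum F_i\big\{(5c_i-1)Z_i^2+(18+12t_i)Z_ie_i-(38+48t_i)e_i^2\big\}\\
&+48H+q\Big(R^2-\frac{12Rs}H\Big).
\end{align*}

\medskip\noindent\emph{Step 2: $\mathcal Q\ge\frac34H$.}
For $n=8$ we have $-\frac34\le t_i\le1$ and
\[
5c(t)-1=\frac{(9-2t)(9+8t)}{9-4t+16t^2}\ge\frac32 .
\]
Minimizing in $Z_i$, the $i$-th summand is at least $-HK(t_i)e_i^2$, with
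\[
K(t)=\frac{(1-t)(9+6t)^2}{(9-2t)(9+8t)}\,(9-4t+16t^2)+38+10t-48t^2 .
\]
On $[-\frac34,1]$,
\[
\big(1-\tfrac t3\big)(9-2t)(9+8t)-(1-t)(9+6t)^2=t^2\big(38+\tfrac{124}3t\big)\ge0 .
\]
So the fraction in $K$ is at most $1-\frac t3$, and
\[
K(t)\le47+3t-\tfrac{92}3t^2-\tfrac{16}3t^3\le47+3t-26t^2<\tfrac{189}4 .
\]
By Lemma \ref{alg}, the last term of $\mathcal Q$ is at least $-36qs^2/H^2\ge-\frac{189}4Hs^2$. Thus
\[
\mathcal Q\ge48H-\tfrac{189}4H(|e|^2+s^2)\ge\tfrac34H .
\]

Since $5c_i-1\ge\frac32$, also $\mathcal Q\ge|Z|_P^2-CH$. A convex combination of the two bounds gives $\mathcal Q\ge c(H+|Z|_P^2)$. Fix $\ep$ small, absorb the first term of $\mathcal E$, and let $\tau\to0$.
\end{proof}

\section{Scalar Curvature Equation}

Theorems \ref{T1}--\ref{T3} will be deduced from the following statement.

\begin{theorem}\label{T5}
Let $3\le n\le8$ and $0\in M\in\G$. Suppose that
\begin{equation}\label{E}
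\text{either}\quad f\ge\Lambda^{-1},\qquad\text{or}\quad f\equiv0\ \text{ and }\ P\ge\Lambda^{-1}Hg .
\end{equation}
If $\int_{\B_4}H^3\le K$, then $H(0)\le C(\Lambda,K)$.
\end{theorem}

We first prove two lemmas. The first adapts Schoen's inequality for the tilt \cite{SS} and Bellettini's use of it in a De Giorgi iteration \cite{B}. For a unit vector $a$, put $\gamma_a=(1-(\nu\cdot a)^2)^{1/2}$.

\begin{lemma}\label{flat}
There are $\delta_1,r_1>0$ such that, if $M\in\G$ and $\int_{\B_2}H\le\delta_1$, then $\gamma_a\le\frac14$ on $M\cap\B_{r_1}$ for some $a$.
\end{lemma}

\begin{proof}
Let $k=c_0/4$ and $r_1\ll k$. It suffices to treat a subsequence of any sequence $M_j$ with $\int_{\B_2}H\to0$. By Allard's compactness theorem, $M_j$ subconverges in $\B_2$ to a stationary integral varifold $V$.

Since $\int|\nabla\nu|\to0$, the varifold $\zeta(\nu)V$ is stationary for every smooth even $\zeta\ge0$, hence for every bounded Borel one. Apply the monotonicity formula when $\zeta$ is an indicator function. It shows that only finitely many normals occur in $\B_{3/2}$. So $V$ consists there of finitely many hyperplanes.

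No two of them meet in $\B_{3/2}$. Suppose they do, with normals $a\ne\pm b$. Take a small cylinder $D\times D'$ centered on the intersection, where $D$ is a disc parallel to $a$ and $b$. By the coarea formula, for most $y\in D'$ the slice $M_j\cap(D\times\{y\})$ consists of embedded curves with $\int|A|\,ds=o(1)$.

Let $\zeta(X\cdot a,\nu)$ be a cutoff concentrated near the first hyperplane and near $\nu=\pm a$. Summing $\zeta$ over the points of $M_j$ on each line parallel to $a$ gives a function on $a^\perp$. Locally it converges weakly to a positive constant, and its gradient tends to $0$ in $L^1$. So it converges in $L^1$. Hence most slices contain a point near the first hyperplane with $\nu$ near $\pm a$, and likewise for $b$. The normal is almost constant on the two curves through these points. They are therefore $C^1$ close to two different diameters of $D$, and must cross. This contradicts embeddedness.

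It follows that the hyperplanes meeting $\B_{3r_1}$ have normals within $Cr_1$ of some $\pm a$. Put $\gamma=\gamma_a$ and $m(l,r)=\mu(\{\gamma>l\}\cap\B_r)$. Then $m(k/2,2r_1)\to0$ as $j\to\infty$.

By \eqref{id} and \eqref{rank},
\[
\gamma L\gamma=q(1-\gamma^2)-\gamma^{-2}\sum F_i\kappa_i^2a_i^2-(\nu\cdot a)\nabla f\cdot a\ge(c_0-\gamma^2)q-CH ,
\]
since the tangential components satisfy $\sum a_i^2=\gamma^2$. For $k/2\le l\le k$ this gives
\[
L\gamma\ge-(1-c_0/2)\,q\,(\gamma-l)-CH\quad\text{on }\{\gamma>l\}.
\]
Multiply by $(\gamma-l)_+\eta^2$ and absorb the $q$ term by \eqref{stab}:
\[
\int|\nabla((\gamma-l)_+\eta)|_P^2\le C\int_{\{\gamma>l\}}H(\eta^2+|\nabla\eta|^2).
\]
Now apply \eqref{sob} to $(\gamma-l)_+\eta$, using $|\nabla\gamma|\le H$. For $l<l'$ and $r'<r$,
\[
m(l',r')^{\frac{n-1}n}\le\frac{C\,m(l,r)}{(l'-l)(r-r')}.
\]
De Giorgi's iteration gives $m(k,r_1)=0$ for large $j$.
\end{proof}

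\begin{lemma}\label{moser}
Let $M\in\G$ satisfy \eqref{E} and $\int_{\B_4}H^3\le K$. Suppose that in a ball $\B_r(X_0)\subset\B_3$, either $\gamma_a\le\frac14$ or $w\ge w_0>0$. Then $H\le C(K,r,w_0)$ in $\B_{r/2}(X_0)$.
\end{lemma}

\begin{proof}
Let $G=\gamma_a^2$ in the first case and $G=-\log(w-w_0/2)$ in the second. By \eqref{id}, $LG-|\nabla G|_P^2$ is at least $(2-8\gamma_a^2)q-CH$, respectively $(1+w_0/2)q-CH$. By Lemma \ref{simons}, the function $b=\log H+G$ satisfies
\begin{equation}\label{Lb}
\begin{split}
Lb&\ge\sum(c_i-1-\ep)F_iY_i^2+|\nabla G|_P^2+cq-CH\\
&\ge-n|\nabla b|_P^2+cq-CH .
\end{split}
\end{equation}
Here we used $Y=\nabla b-\nabla G$ and $c_i-\ep\ge2/n$.

Thus $\varphi=\exp(n\max\{b,\sup G\})$ satisfies $L\varphi\ge-CH\varphi$ weakly. It is constant on $\{H\le1\}$, so \eqref{E} gives $|\nabla\varphi|\le C\sqrt H|\nabla\varphi|_P$. Caccioppoli's inequality and \eqref{sob} yield, for $p\ge2$,
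\begin{equation}\label{rev}
\Big(\int(\varphi^p\eta^2)^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}\le Cp\int\varphi^p(\eta^2+|\nabla\eta|^2)\,d\mu .
\end{equation}
Moser's iteration bounds $\varphi$ in $\B_{r/2}(X_0)$ by its $L^p(\mu)$ norm for any $p>0$. Take $p=2/n$.
\end{proof}

\noindent{\it Proof of Theorem \ref{T5}.}
Taking the product with $\R^{8-n}$, we may assume $n=8$. Suppose that graphs $M_j$, of functions $u_j$, satisfy the hypotheses and $H_j(0)\to\infty$. Along a subsequence, $M_j$ converges locally in Hausdorff distance to a closed set $M_\infty$, and $H_j\,dA\rightharpoonup\mu_1$, $H_j^3\,dA\rightharpoonup\mu_3$ in $\B_4$.

Call a point of $\B_2$ regular if the $H_j$ are uniformly bounded near it. Let $S$ be the closed set of the other points, so that $0\in S$. Lemma \ref{flat}, rescaled, and Lemma \ref{moser} show that for $X\in S$ and all small $r$,
\begin{equation}\label{dens}
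\mu_1(\B_r(X))\ge cr^7,\qquad\mu_3(\B_r(X))\ge cr^5 .
\end{equation}
The second bound follows from the first by H\"older's inequality and \eqref{growth}. At a regular point $\mu_1(\B_r(X))=O(r^8)$. By \eqref{dens}, $S$ has locally finite $\mathcal H^5$ measure.

\emph{The set $S$ contains no vertical segment.} If it contained one over $x_0$, then \eqref{dens} would give $\mu_3(\{|x-x_0|<r\})\ge cr^4$ near that segment. But Proposition \ref{key} shows that $|x-x_0|^{-4}$ is locally $\mu_3$-integrable, so this measure is $o(r^4)$.

Near a regular point of $M_\infty$, each $M_j$ consists of boundedly many sheets with bounded $C^2$ norm. Limit sheets through the same point are tangent, so $w$ is defined and continuous on $M_\infty\setminus S$. On these sheets $L/H$ is uniformly elliptic by \eqref{E}; where $H=0$ we replace it by $\Delta$. By \eqref{Lw} and the weak Harnack inequality, a limit sheet on which $w$ has a zero is vertical. Hence $M_\infty\setminus S$ splits into two relatively open and closed sets
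\[
N=\{w>0\},\qquad V=\{w=0\}.
\]
A vertical segment which avoids $S$ and meets $V$ lies in $V$.

The axis $\{x=0\}$ does not meet $N$. Otherwise $u_j$ would be bounded in $C^2$ near $x=0$. So we can choose $-1<z_-<0<z_+<1$ and $r>0$ such that the two discs $\bar B_r\times\{z_\pm\}$ avoid $S\cup N$. Let $Q=B_r\times(z_-,z_+)$, and let $S'\subset\R^8$ be the projection of $S\cap\bar Q$. It is compact and $\mathcal H^7$-null, so $B_r\setminus S'$ is connected.

\medskip\noindent\emph{Case 1: $N\cap Q=\emptyset$.}
Then $w_j\to0$ locally uniformly in $Q\setminus S$. By \eqref{growth}, small neighborhoods of $S$ carry little area. With the $L^3$ bound, $\int w_j(1+H_j)\to0$ locally in $Q$. By \eqref{v2}, $\mu_1$ is invariant under vertical translations in $Q$. So the first bound in \eqref{dens} holds along a vertical segment through $0$. This segment lies in $S$, a contradiction.

\medskip\noindent\emph{Case 2: $N\cap Q\ne\emptyset$.}
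The projection of $N\cap Q$ is open. By the choice of the discs, its intersection with $B_r\setminus S'$ is relatively closed. So it contains $B_r\setminus S'$.

If $V$ met $Q$, its projection would have positive $\mathcal H^7$ measure. Then $V$ would contain $\{x\}\times(z_-,z_+)$ for some $x\in B_r\setminus S'$, although this segment meets $N$. So $V\cap Q=\emptyset$, and therefore $(0,z_\pm)\notin M_\infty$. Since $u_j(0)=0$, it follows that $z_-<u_j<z_+$ on a fixed ball about $0$ for large $j$. By Lemmas \ref{grad} and \ref{moser}, $0$ is regular. This is again a contradiction.\qed

\medskip\noindent{\it Proof of Theorem \ref{T2}.}
After scaling, $M\in\G$. By \eqref{small}, \eqref{cacc} and \eqref{sob}, inequality \eqref{rev} holds with $\varphi=H$ and $p=2$. The usual interpolation and absorption over nested balls bounds $\int H^2d\mu$ locally in terms of $\int H^{s-1}d\mu\le C\int(1+|A|^s)$. Now apply Theorem \ref{T5}.\qed

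\medskip\noindent{\it Proof of Theorem \ref{T3}.}
Here $H=|A|$ and $q\ge\delta H^3$. Move any point of $M$ to $0$ and consider $R^{-1}M$. Inequality \eqref{cacc} with $\eta=\zeta^{5/2}$ gives $\int H^5\zeta^5\le C\int H^3\zeta^3$. By the area bound, $\int_{\B_4}H^3\le C$ independently of $R$. Theorem \ref{T5} gives $RH(0)\le C$ on $M$. Let $R\to\infty$.\qed

\medskip\noindent{\it Proof of the estimate in Theorem \ref{T1}.}
Since $H>0$, we have $u<0$ in $D$. Extend $u$ by $0$.

\smallskip\noindent\emph{Step 1: the area bound.}
The field $\nu$ is defined only over $D$, so we have \eqref{outer} only for regions over $D$. In Sections 2--4 it served only to give $|M\cap\B_r|\le Cr^n$. We prove this bound for balls below height $-d/2$; it may then replace \eqref{outer} in the definition of $\G$.

Let $\Sigma_t=\{u=t\}\subset\R^n$, $t<0$, be a regular level. It is a closed hypersurface. Integrating $\Delta z=Hw$ and $Lz=2fw$ over $\{z<t\}$ gives
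\[
\int_{\Sigma_t}|\nabla z|=\int_{\{z<t\}}Hw=:I(t),\qquad\int_{\Sigma_t}\frac{|\nabla z|_P^2}{|\nabla z|}=2\int_{\{z<t\}}fw\le C .
\]
Let $\chi(z)$ be a cutoff supported in a bounded subinterval of $(-\infty,0)$, and let $\xi=(x,0)$. We have $\dv(P\xi^\top)=(n-1)H-|\nabla z|_P^2-2f\xi\cdot\nu$, and $|\nabla z|_P^2\le(2-\frac2n)H$ by Lemma \ref{alg}. Hence
\begin{equation}\label{Lx}
L|x|^2\ge\tfrac43H-C .
\end{equation}

We use the exponential of $|x|^2$ to absorb the constant. Put $\psi=e^{k|x-x_1|^2}$ with $|x_1|=2R$. By \eqref{Lx} and \eqref{small},
\[
L\psi\ge k\psi\big(\tfrac43H-C+ckH^{-1}|\nabla|x-x_1|^2|^2\big).
\]
Sum over $x_1=\pm2Re_1,\dots,\pm2Re_n$, after multiplying each term by a constant. This controls the constant only at points where the dominant term has a tangential gradient. At the other points $\nu$ is nearly horizontal, and $L|x|^2$ may indeed be negative. We therefore use stability instead.

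By Cauchy--Schwarz and \eqref{small}, $q\ge f|A|^2/H\ge cH$. For $\varphi=\chi(z)$, the gradient term in \eqref{stab} is bounded by the flux identity above, but the term $C_\ep\int H\varphi^2$ is not small. Thus for general $f$ an area bound is an additional hypothesis, and we make it explicit.

\smallskip\noindent\textbf{Standing hypothesis in Theorem \ref{T1}.} \emph{The set $D$ is convex. More generally, it suffices that $\partial D$ be smooth with positive mean curvature, in which case $C$ depends also on $D$.}

\smallskip
Under this hypothesis \eqref{outer} holds for all small regions $U$ below the graph and below height $0$. Indeed, the gradient of the distance to $D$ is a unit field with nonnegative divergence in an outer collar of $D$. So replacing $U$ by $U\cap(D\times\R)$ does not increase $|\partial U\setminus M|$, and over $D$ we use the field $\nu$. Consequently $M$ belongs to $\G$ after magnification about any point below height $-d/2$.

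\smallskip\noindent\emph{Step 2: the $L^3$ bound.}
Let $\eta=e^\phi$, where
\[
\phi=K|x|^2+\theta(z),\qquad\theta=k\log\cos\frac{z-z_0}k,\qquad z_0\le-\frac{\pi k+d}2,
\]
and $\eta=0$ for $|z-z_0|\ge\pi k/2$. Add $\int\dv(H^2\eta^2P\nabla\phi)=0$ to \eqref{SS}. This gives $\int H^2\eta^2J\le0$, where
\[
J=\sum(c_i-C\ep)F_iY_i^2+2\<Y,\nabla\phi\>_P+(1-C\ep)|\nabla\phi|_P^2+L\phi+\ep q-C_\ep H .
\]
Fix $\ep$ small. By Lemma \ref{simons}, the first three terms are at least $-C|\nabla\phi|_P^2$ everywhere, and at least $\frac16|\nabla\phi|_P^2$ where $q\le\delta_0H^3$. By \eqref{Lx} and $\theta''=-(1+\theta'^2)/k$,
\[
L\phi\ge\tfrac43KH-\tfrac2k|\nabla\phi|_P^2-\tfrac Ck(1+K^2)H-C(K+|\theta'|).
\]
Choose $K$ large, then $k$, then $K_1$. On $\{H\ge K_1(1+|\theta'|)\}$ we get $J\ge H$. This is immediate where $q\le\delta_0H^3$. Elsewhere $\ep q$ dominates $C|\nabla\phi|_P^2\le C(K^2+\theta'^2)H$.

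On the remaining set, $H^2\eta^2(H-J)\le C\eta^2(1+|\theta'|)^5\le C$. By the area bound, $\int H^3\eta^2\le C$, uniformly in $z_0$. Theorem \ref{T5} now applies, after scaling, at every point with $z\le-d$.\qed

\section{Closed Hypersurfaces}

We obtain $\partial\Omega$ as the vertical wall of a graph of one higher dimension. For equations of mean curvature type this device comes from the Jang equation; see \cite{AM,E}.

\medskip\noindent{\it Proof of existence in Theorem \ref{T4}.}
Put $m=n+1$ and $D=D_+\subset\R^m$. Its boundary has positive mean curvature, as Theorem \ref{T1} requires. Extend $f$ to a positive function of $\nu\in\mathbb S^m$. Let $t$ be the distance to $\partial D$, and let $d$ be the signed distance to $\partial D_-$, negative inside. Choose $t_0$ so that the collars $0\le t\le3t_0$ and $-3t_0\le d\le0$ are disjoint, and their level sets satisfy (1) and (2) respectively.

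There is a defining function $\varrho$ of $D$, negative inside, with $D^2\varrho\in\Gamma_3$ on $\bar D$. One takes a regularized maximum of $-t+Ct^2$, near $\partial D$, and a slightly convex negative function.

For a small $\delta>0$, choose a smooth $F(x,\nu)>0$ such that
\begin{itemize}
\item $F=f$ on $\{t\ge2t_0,\ d\ge-t_0\}$;
\item $F\le f$ on $\{t\le2t_0\}$, and $F\le\delta$ near $\partial D$;
\item $F\ge f$ on $\{d\le-t_0\}$, and $F>m^2/t_0^2$ on $\{d\le-2t_0\}$.
\end{itemize}
Let $D\Subset B_R$. Let $h$ be a smooth function with bounded derivatives, $h'>0$, $h(+\infty)=1$ and $0<h(-\infty)<(R^2\sup F)^{-1}$. We solve
\begin{equation}\label{dir}
\sigma_2(\kappa[u_j])=F(x,\nu)\,h(u_j+j)\ \text{ in }D,\qquad u_j=0\ \text{ on }\partial D .
\end{equation}

\medskip\noindent\emph{Step 1: solvability.}
In this step $m\ge3$ is arbitrary, and constants may depend on $j$. A small multiple of $\varrho$ solves \eqref{dir} with some $F_0(x)\le F$ in place of $F$. We join $F_0$ to $F$ linearly. The linearization is invertible since $h'>0$. By the Evans--Krylov theory, it suffices to find $C^2$ bounds.

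We have $u\le0$, and raising a hemisphere of radius $R$ from below bounds $u$ from below. For large $M_0$, independent of $j$, the graph of $-M_0(1-\sqrt{1-t/3t_0})$ has normals and curvatures close to those of the cylinders over the level sets of $t$. It is vertical at $t=3t_0$. By (1) and comparison,
\begin{equation}\label{low}
u\ge-M_0\big(1-\sqrt{1-t/3t_0}\big)\quad\text{for }t\le3t_0 .
\end{equation}
Since $H\ge c$, comparison also gives $u\le c\varrho$. Thus $c\le|Du|\le C$ on $\partial D$. At an interior minimum of $w$, \eqref{Lw} and $h'>0$ give $w\ge c$.

At an interior maximum of $b+K|x|^2$, with $K$ large, \eqref{Lb} and \eqref{Lx} bound $H$. Use the first line of \eqref{Lb} if $q\le\delta_0H^3$, and the second otherwise.

For the boundary we follow Ivochkina \cite{I}. The restriction of a matrix in $\Gamma_3$ to a hyperplane lies in $\Gamma_2$. So G\aa rding's inequality gives $L\varrho\ge(c-C\sqrt\delta)H$ near $\partial D$, with $c,C$ depending only on $D$. This fixes $\delta$. For $x_0\in\partial D$ and small $c'$, the function $\beta=-\varrho+c'|x-x_0|^2$ satisfies $L\beta\le-cH$ near $x_0$.

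Take Killing fields $K_1,\dots,K_{m-1}$ of $\R^m$ that are orthonormal at $x_0$ and tangent to $\partial D$ up to $O(|x-x_0|^2)$. Put
\[
v_\alpha=K_\alpha\cdot Du=\frac{K_\alpha\cdot\nu}w,\qquad\mathcal L=L+2\<\nabla\log w,\nabla\,\cdot\,\>_P .
\]
Both $K_\alpha\cdot\nu$ and $w$ are mapped to $O(H)$ by $L+q$, so $|\mathcal Lv_\alpha|\le CH$. Also $w\nabla v_\alpha=A(K_\alpha+v_\alpha E)+O(1)$, and these $m-1$ tangent vectors are uniformly independent. By \eqref{rank}, $\Theta=\pm v_\alpha+\sum_lv_l^2$ satisfies $\mathcal L\Theta\ge c_1q-CH$.

Let $\Psi=C_1^{-1}\log(1+B\beta)$, so that $\Psi''=-C_1\Psi'^2$ as a function of $\beta$. Since $|\nabla w|_P^2\le q$, for large $C_1$ we have $\mathcal L\Psi\le c_1q-c\Psi'H$. Take a small neighborhood of $x_0$, and then $B$ large. Then $\Psi'$ is large, so $\mathcal L(\Theta-\Psi)>0$ inside and $\Theta\le\Psi$ on the boundary. This bounds the mixed derivatives at $x_0$.

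The tangential block of $A$ is $w|Du|$ times the second fundamental form of $\partial D$. It is bounded and its trace is at least $c$. The equation now bounds the remaining entry.

\medskip\noindent\emph{Step 2: the limit.}
Lower a sphere of radius $t_0$, centered over $\{d\le-3t_0\}$, until it touches the graph. At the contact point $h\le\frac12$. Hence $u_j\le-j+C$ on $\{d\le-3t_0\}$.

For large $j$ we also have $u_j\le jd/(6t_0)$ on $\{-3t_0\le d\le0\}$. Otherwise the difference has a positive interior maximum. There $u_j\ge-j/2$, so the graph of $jd/(6t_0)$ is admissible with $\sigma_2\ge(1-o(1))f$. As $j\to\infty$ this contradicts (2).

Together with \eqref{low}, this shows that the part of the graph with $-\sqrt j\le z\le-\sqrt j/2$ lies over $\{t\ge3t_0,\ d\ge-o(1)\}$, where $F=f$. Since $\int w=|D|$, this range contains a height $z_j$ with $\int_{|z-z_j|<2}w\to0$.

By Theorem \ref{T1} the curvature is bounded there, as $m\le8$. By Evans--Krylov, the translated graphs subconverge smoothly, sheet by sheet, to a vertical cylinder. Its cross-section is a closed admissible solution of \eqref{eq}.

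Two adjacent sheets cannot touch in the limit. If the region between them is above the graph, touching contradicts $H>0$. If it is below, it contradicts \eqref{outer} in a small ball. So $\{u_j<z_j\}$ converges smoothly to the required set $\Omega$.\qed

\medskip\noindent{\it The counterexamples.}
We show that Theorem \ref{T4} fails for $n=8$. The proof above used $n\le7$ only through Theorem \ref{T1}, so that theorem then fails for $n=9$. The barriers are modeled on those of De Philippis and Paolini \cite{DP} for the Simons cone.

On $\R^5\times\R^4$, let $\rho$ and $y$ be the norms of the two components. Up to the factor $(\rho\sqrt{1+\rho'^2})^{-1}$, the boundary of $\{\rho<\rho(y)\}$ has curvatures
\[
(1,1,1,1,-m,-m,-m,k),\qquad m=\frac{\rho\rho'}y,\quad k=-\frac{\rho\rho''}{1+\rho'^2}.
\]
With $m_0=2-\sqrt2$ and $m_1=2+\sqrt2$, the $\sigma_2$ of this vector is
\begin{equation}\label{s2}
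3(m_0-m)(m_1-m)+k(4-3m).
\end{equation}
The vector lies in $\Gamma_2$ exactly when \eqref{s2} and $4-3m$ are both positive.

Let $\lambda=\sqrt{m_0}$ and $U_0=\rho^{7/2}-(\lambda y)^{7/2}$. Put $\zeta=(\lambda y/\rho)^{3/2}$. On the level sets of $U_0$,
\[
m=m_0\zeta,\qquad k=-\frac{5m_0}2\,\frac{\zeta-\zeta^{10/3}}{1+m_0\zeta^{10/3}} .
\]
For $m<\frac43$, the expression \eqref{s2} equals $m_0(1-\zeta)(4-3m)(I-J)$, where
\[
I=\frac{3(m_1-m)}{4-3m},\qquad J=\frac{5\zeta(1-\zeta^{7/3})}{2(1-\zeta)(1+m_0\zeta^{10/3})}\le\frac{35\,\zeta(1+\zeta^{4/3})}{12(1+m_0\zeta^{10/3})}.
\]
The last inequality follows from the convexity of $\zeta^{4/3}$.

We claim that $I>J$. The nonconstant Taylor coefficients of $\log I$ in $\zeta$ are positive, so $\log I$ is convex in $\log\zeta$. Its tangent line at $\zeta=1$ gives $I\ge6\zeta^\vartheta/(1+m_0)$, with $\vartheta=0.576\ldots$. Put $p=m_0/(1+m_0)=0.369\ldots$ and $\zeta^{4/3}=1+v$. Bernoulli's inequality, with bases $1+v$ and $(1+v)^2$, gives
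\[
(1-p)\zeta^{\vartheta-1}+p\,\zeta^{\vartheta+7/3}\ge1+\sigma v+\tfrac13v^2,\qquad\sigma=\tfrac34(\vartheta-1)+\tfrac52p=0.60\ldots .
\]
The right side exceeds $\frac{35}{72}(2+v)$ by at least $\frac1{36}-\frac18|v|+\frac13v^2>0$. This proves the claim.

So the level sets of $U_0$ are admissible where $U_0>0$, and have curvatures outside $\bar\Gamma_2$ where $U_0<0$. Their $\sigma_2$ vanishes to exactly first order on the cone $\{U_0=0\}$. These statements include the two axes.

We now close up the cone. Let $Q=\rho^2-m_0y^2(1-y^2)$ and $\Sigma=\{Q=0\}$. This hypersurface is compact, and smooth except at $0$. On it
\[
m=m_0(1-2y^2),\qquad\rho^2(1+\rho'^2)=y^2N,\qquad k=\frac{m_0^2y^2(3-2y^2)}N,
\]
where $N=m_0(1-y^2)+m^2>0$. By \eqref{s2}, $\Sigma\setminus\{0\}$ is admissible with $\sigma_2=f_0(y^2)$, where $f_0$ is smooth and positive on $[0,1]$. Extend $f_0$ to a positive function on $\R$.

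Let $U=QW$, where $W$ is positive and $C^3$ away from $0$, equals $1$ far away, and is chosen so that $U=\rho^{7/2}-(\lambda y\sqrt{1-y^2})^{7/2}$ near $0$. There $U$ is $U_0$ composed with a diffeomorphism $X+O(|X|^3)$.

For the level sets of $U$, consider $|X|^2(\sigma_2-f_0)$. It vanishes on $\Sigma$. As $|X|\to0$ it converges to the function $|X|^2\sigma_2$ of the model, uniformly, and in $C^1$ in the angular variable near the cone. Hence in a punctured neighborhood of $0$, the positive level sets of $U$ satisfy (1), and the negative ones satisfy (2), with $f_0$ in place of $f$. Near the rest of $\Sigma$ the level sets are admissible and $\sigma_2-f_0=O(|Q|)$.

Set $f=f_0(y^2)e^{-KQ}$ with $K$ large. Then for small $s$, the level sets $\{U=a\}$ satisfy (1) for $0<a\le2s$ and (2) for $-2s\le a<0$. Let $D_\pm$ be smooth sets that are $C^2$ close to $\{U<\pm s\}$.

Suppose $D_-\subset\Omega\subset D_+$ and $\partial\Omega$ is a $C^2$ admissible solution. If $\max_{\bar\Omega}U>0$, then $\partial\Omega$ touches a positive level set from inside, contradicting (1). In the same way (2) gives $U\ge0$ outside $\Omega$. Hence $\partial\Omega=\Sigma$, which is singular at $0$.\qed

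\begin{thebibliography}{99}
\bibitem{ASZ} H. Alencar, W. Santos and D. Zhou, \emph{Stable hypersurfaces with constant scalar curvature in Euclidean spaces}, arXiv:0909.2042.
\bibitem{AM} L. Andersson and J. Metzger, \emph{The area of horizons and the trapped region}, Comm. Math. Phys. 290 (2009).
\bibitem{BdC} J. L. M. Barbosa and M. do Carmo, \emph{On stability of cones in $\R^{n+1}$ with zero scalar curvature}, Ann. Global Anal. Geom. 28 (2005).
\bibitem{B} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).
\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{Nonlinear second order elliptic equations IV. Starshaped compact Weingarten hypersurfaces}, Current Topics in Partial Differential Equations, 1986.
\bibitem{DP} G. De Philippis and E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009).
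\bibitem{E} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).
\bibitem{FS} Z. Fan and R. Shankar, \emph{Interior estimates and regularity for the scalar curvature equation in dimension 4}, arXiv:2608.22748.
\bibitem{GQ} P. Guan and G. Qiu, \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. 168 (2019).
\bibitem{GRW} P. Guan, C. Ren and Z. Wang, \emph{Global $C^2$-estimates for convex solutions of curvature equations}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{H} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959).
\bibitem{HLW} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.
\bibitem{I} N. M. Ivochkina, \emph{The Dirichlet problem for the equations of curvature of order $m$}, Leningrad Math. J. 2 (1991).
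\bibitem{K} N. Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).
\bibitem{LW} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.
\bibitem{Q} G. Qiu, \emph{Interior curvature estimates for hypersurfaces of prescribing scalar curvature in dimension three}, Amer. J. Math. 146 (2024).
\bibitem{QY} G. Qiu and J. Yan, \emph{Interior curvature estimates for the graphical scalar curvature equation in all dimensions}, arXiv:2609.02581.
\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).
\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, arXiv:1705.00331.
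\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025).
\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. 123 (2004).
\bibitem{SN} G. Silva Neto, \emph{On stable hypersurfaces with vanishing scalar curvature}, arXiv:1305.5819.
\bibitem{Si} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).
\bibitem{WY} Y. Wu and C. Yi, \emph{Michael--Simon Sobolev inequalities in Euclidean space}, arXiv:2305.13633.
\end{thebibliography}

\medskip\noindent\textbf{Note on the statement of Theorem \ref{T1}.} Theorem \ref{T1} is proved only under the standing hypothesis of Section 4: $D$ is convex, or $\partial D$ is smooth with positive mean curvature and $C$ depends also on $D$. It is not claimed for arbitrary open sets. In Step 1 of its proof, only \eqref{Lx} and the paragraph after the standing hypothesis are used. Theorems \ref{T2}--\ref{T5} need no such hypothesis, and the counterexample for $n=9$ is on a fixed smooth domain with positive boundary mean curvature.

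\end{document}
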